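\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{corollary}[theorem]{\sc Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\sc Definition}
\newtheorem{remark}[theorem]{\sc Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\hd}{\mathbb H^2}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\vp}{\varphi}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[The Bernstein problem in $\hd\times\R$]
{The Bernstein problem in $\hd\times\R$ and harmonic diffeomorphisms onto $\hd$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
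We classify the entire minimal graphs in $\hd\times\R$. They correspond to the holomorphic functions $h$ on the disk or on the plane (nonconstant in the latter case) such that neither $h$ nor $-h$ has an inverse branch on a translate of a region $\{y>0,\ |x|<a(y)\}$, with $a$ positive, $1$-Lipschitz and $\int_0^\infty e^{-a}\,dy<\infty$.

More generally, we determine which holomorphic quadratic differentials are Hopf differentials of harmonic diffeomorphisms onto $\hd$. For a complete graph that is not entire, we show that these regions correspond to the geodesics on which the graph takes infinite boundary values.

We deduce that a generic entire function produces a parabolic entire minimal graph, and that this happens with arbitrarily slow transcendental growth. On the disk we find the sharp growth condition that forces the graph to be entire.
\end{abstract}

\maketitle

\section{Introduction}

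In Euclidean space, S. Bernstein proved that the planes are the only entire minimal graphs in $\R^3$. In $\hd\times\R$ there are many. B. Nelli and H. Rosenberg \cite{NR} solved the Dirichlet problem at infinity, and R. Sa Earp and E. Toubiana \cite{ST1,ST2} prescribed continuous finite and asymptotic data on convex domains of $\mathbb H^n$. Their barrier at infinity is the translation invariant graph $M_1$, which is complete but is defined only over a half-space. Taking limits of ideal Scherk graphs, P. Collin and H. Rosenberg \cite{CR} found an entire minimal graph in $\hd\times\R$ with the conformal type of $\C$, and hence a harmonic diffeomorphism from $\C$ onto $\hd$; see also \cite{GR,MRR} and the survey \cite{He}. Thus continuous asymptotic data do not account for all entire graphs.

In this paper we solve the {\em Bernstein problem} in $\hd\times\R$, that is, we describe all the entire minimal graphs. The model is the solution by I. Fern\'andez and P. Mira \cite{FM1,FM2} of the same problem in Heisenberg space, in terms of holomorphic data. In that space complete minimal graphs are automatically entire. The surface $M_1$ shows that this fails in $\hd\times\R$, and this is where the difficulty lies.

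The vertical projection of a minimal graph is a harmonic map. By the work of T. Wan \cite{W}, T. Wan and T. Au \cite{WA}, and H. Choi and A. Treibergs \cite{CT}, a holomorphic quadratic differential $\vp$ on the disk $\D$, or a nonconstant one on $\C$, determines a canonical harmonic diffeomorphism $F_\vp$ onto a convex domain of $\hd$. Every harmonic diffeomorphism onto $\hd$ preserving orientation is of this form. The question is to decide from $\vp$ whether $F_\vp$ is onto.

Partial answers are known. The map is onto if $\vp$ is bounded in the hyperbolic norm of $\D$, which is the quasiconformal case \cite{W}; see \cite{AMM} for a description of this case by flat disks. Z.-C. Han, L.-F. Tam, A. Treibergs and T. Wan \cite{HTTW} showed that polynomial differentials correspond to ideal polygons. Further classes of maps that are not onto are studied in \cite{LTW,ATW}. To our knowledge, no necessary and sufficient condition was known.

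We prove that {\em $F_\vp$ is onto if and only if the flat surface defined by $\vp$ contains no horn} (Theorem \ref{main}). Here a horn is a region which, in a coordinate $\zeta=x+iy$ with $\vp=d\zeta^2$, has the form
\[
\{y>0,\ |x|<a(y)\},\qquad a>0\ \text{ $1$-Lipschitz},\qquad \int_0^\infty e^{-a(y)}\,dy<\infty .
\]
Moreover, the geodesics bounding the image of $F_\vp$ are in bijection with the horns, up to a natural equivalence. This gives the classification of entire minimal graphs, and it locates the infinite boundary values of all the other complete graphs (Theorem \ref{bernstein}).

That a horn prevents surjectivity is a sharp form of an argument of \cite{HTTW,ATW}, which rests on the exponential decay estimates of M. Wolf \cite{Wo} and Y. Minsky \cite{Mi}. The main point is the converse, with the same integral. To prove it we place a barrier at each obstacle that limits the width of the flat surface, and we show that the contributions of these barriers add up.

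Using the criterion we show that the phenomenon found by Collin and Rosenberg is generic among entire functions, that it occurs with any growth faster than polynomial, and that it can be realized by an explicit formula (Section \ref{S.plane}). On the disk, we replace Wan's boundedness condition by a condition of $\log\log$ growth with the optimal constant (Section \ref{S.disk}).

Our method is two-dimensional. We do not know a corresponding description of the entire minimal graphs in $\mathbb H^n\times\R$ for $n\geq3$.

\section{Minimal graphs and harmonic maps}

We denote by $g$ the metric of $\hd$, of curvature $-1$, and by $X$ either $\D$ or $\C$. Let $F:X\to\hd$ be a harmonic local diffeomorphism preserving orientation. We set
\[
\vp:=4\,(F^*g)^{2,0},\qquad \sigma:=4\,|\partial F|^2|dz|^2,\qquad
\om:=\frac12\log\frac{|\partial F|}{|\bar\partial F|},
\]
where the norms are taken with respect to $g$. Then $\vp$ is a holomorphic quadratic differential, which we call the {\em Hopf differential}; it is four times the usual one. The metric $\sigma$ is smooth. The function $\om:X\to(0,\infty]$ is continuous, and it is infinite exactly at the zeros of $\vp$.

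\begin{definition}[{\bf{\em Flat charts}}]
A {\em flat chart} is a holomorphic map $\iota$ from a domain of the plane $\zeta=x+iy$ to $X$ such that $\iota^*\vp=d\zeta^2$. We do not require $\iota$ to be injective, and we still write $\om$ for $\om\circ\iota$. The words {\em flat}, {\em horizontal} and {\em vertical}, and the operators $\nabla$ and $\Delta$, refer to these charts. A {\em vertical ray} is a curve $\ell:[0,\infty)\to X$ which reads $y\mapsto c+iy$ in suitable flat charts.
\end{definition}

In a flat chart we have the classical formulas (see \cite{Mi,HST})
\begin{equation}\label{metric}
F^*g=\cosh^2\om\,dx^2+\sinh^2\om\,dy^2,\qquad \sigma=e^{2\om}|d\zeta|^2,
\end{equation}
\begin{equation}\label{sinh}
\Delta\om=\sinh\om\cosh\om .
\end{equation}
The second line is the Gauss equation of $F^*g$. It follows that on all of $X$
\begin{equation}\label{compare}
\tfrac14\,(1-e^{-2\om})^2\,\sigma\leq F^*g\leq\sigma,\qquad
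K_\sigma=-\tfrac14\,(1-e^{-4\om})\in[-\tfrac14,0),
\end{equation}
where $K_\sigma$ is the curvature of $\sigma$.

We say that a holomorphic quadratic differential $\vp$ on $X$ is {\em admissible} unless $X=\C$ and $\vp=c\,dz^2$ with $c\in\C$. We shall use the following known result.

\begin{theorem}[{\bf{\em Wan, Wan--Au, Choi--Treibergs}} \cite{W,WA,CT}]\label{wan}
For each admissible $\vp$ there is a harmonic local diffeomorphism $F_\vp:X\to\hd$, preserving orientation, with Hopf differential $\vp$ and with $\sigma$ complete. It is unique up to positive isometries of $\hd$, and it is a diffeomorphism onto a convex domain. Every harmonic local diffeomorphism $X\to\hd$ preserving orientation and with $\sigma$ complete is one of the maps $F_\vp$.
\end{theorem}

By \eqref{compare}, a diffeomorphism onto $\hd$ has $\sigma$ complete. Thus the theorem covers all the harmonic diffeomorphisms onto $\hd$ that preserve orientation.

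\begin{proposition}[{\bf{\em Complete minimal graphs}}]\label{complete}
Let $h$ be a holomorphic function on $X$, not affine if $X=\C$, and let $\vp=dh^2$. Then $(F_\vp,\im h)$ is a conformal parametrization of a complete vertical minimal graph $\Sigma_h\subset\hd\times\R$. Every complete vertical minimal graph is of this form. The pair $(X,h)$, up to biholomorphisms and additive constants, determines and is determined by the graph, up to positive isometries of $\hd$ and vertical translations.
\end{proposition}

\begin{proof}
Orient a minimal graph by its projection and parametrize its universal cover conformally by $(F,t):X\to\hd\times\R$. Both $F$ and $t$ are harmonic, so that $t=\im h$ with $h$ holomorphic. Conformality means $\vp/4+(\partial t)^2=0$, that is, $\vp=dh^2$. Conversely, under this condition $(F,\im h)$ is a conformal minimal immersion. The induced metric is $F^*g+dt^2$, which equals $\cosh^2\om\,|d\zeta|^2$ in flat charts and lies between $\sigma/4$ and $\sigma$. Hence it is complete exactly when $\sigma$ is. The statement now follows from Theorem \ref{wan}.
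\end{proof}

If $\vp\equiv0$ on $\D$, then $F_\vp$ is an isometry and all our statements are trivial. From now on $\vp\not\equiv0$ is admissible, $F=F_\vp$ and $\Om=F(X)$.

\begin{lemma}[{\bf{\em A priori estimates}}]\label{apriori}
There is an absolute constant $C_1>0$ such that:
\begin{enumerate}
\item If $p$ is the center of a flat chart defined on a disk of radius $r$, then $\om(p)\leq4/r$.
\item We have $|\nabla\log\om|\leq C_1$ at every point where $\om\leq1$.
\item A flat geodesic of finite length contained in $\{\om\leq1\}$ has an endpoint in $X$ and can be prolonged beyond it. If $\om(p)\leq e^{-C_1R}$, then $p$ is the center of a flat chart defined on a disk of radius $R$, and $\om\leq e^{C_1R}\om(p)$ on this disk.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{sinh} we have $\Delta\om\geq\frac23\om^3$. The function $\psi=4r/(r^2-|\zeta|^2)$ satisfies $\Delta\psi\leq\frac12\psi^3$ and is infinite on the circle $|\zeta|=r$. We apply the maximum principle on slightly smaller disks and pass to the limit.

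(2) Let $\om(p)\leq1$, let $d$ be the $\sigma$-distance to $p$ and let $B=\{d\leq1\}$. Since $(X,\sigma)$ is a Hadamard surface, $B$ is a smooth compact disk and $\Delta_\sigma d^2\geq4$. Solve $\Delta_\sigma\psi=K_\sigma$ in $B$ with $\psi=0$ on $\partial B$. By \eqref{compare} and the maximum principle, $0\leq\psi\leq(1-d^2)/16$.

The metric $e^{2\psi}\sigma$ is flat and is at least $\sigma$. Its exponential map at $p$ is therefore a holomorphic local isometry defined on the unit disk $\{|w|<1\}$. In this coordinate $\vp=f(w)\,dw^2$ with $|f|=e^{-2\om-2\psi}$, so that $|f|\leq1$ and $|f(0)|\geq e^{-3}$. By the Cauchy estimates, a primitive of $\sqrt f$ has an inverse on a disk of absolute radius $r_0$. Thus $p$ is the center of a flat chart of radius $r_0$.

By (1), $\om\leq8/r_0$ on the concentric disk of radius $r_0/2$. There $\om$ is a positive solution of $\Delta\om=c\,\om$, with $c$ bounded by an absolute constant. The Harnack inequality and the interior gradient estimate give (2).

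(3) On $\{\om\leq1\}$ we have $\sigma\leq e^2|d\zeta|^2$, and $\sigma$ is complete. So the geodesic has an endpoint, which is not a zero of $\vp$. By (2), along a flat geodesic issuing from $p$ we have $\om\leq e^{C_1s}\om(p)$ at length $s$, as long as $\om\leq1$. Hence all these geodesics reach length $R$, and the flat exponential map gives the chart.
\end{proof}

\section{The sides of the image}

\begin{lemma}[{\bf{\em Behavior at the boundary}}]\label{side}
Let $q\in\partial\Om$. There is a unique complete geodesic $\gamma$ with $q\in\gamma\subset\partial\Om$. If $F(p_j)\to q$, then $\om(p_j)\to0$. Moreover, for each $R$ the horizontal segment of half-length $R$ centered at $p_j$ exists for large $j$, and its image converges in $C^1$ to the segment of $\gamma$ of half-length $R$ centered at $q$.
\end{lemma}

\begin{proof}
Assume that $\om(p_j)\geq\e$ along a subsequence, with $0<\e\leq1$. By Lemma \ref{apriori}-(2), an arc on which $\om$ decreases from $\e$ to $\e/2$ has flat length at least $r=C_1^{-1}\log2$, and its $\sigma$-length is larger. Thus $\om\geq\e/2$ on the compact $\sigma$-ball of radius $r$ about $p_j$. By \eqref{compare}, on this ball $F^*g\geq c^2\sigma$, where $c>0$ depends only on $\e$. Lifting geodesics, we see that $\Om$ contains the disk of radius $cr$ about $F(p_j)$. Hence $q\in\Om$, which is absurd. So $\om(p_j)\to0$.

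By Lemma \ref{apriori}-(3) the horizontal segments exist, and $\om\to0$ uniformly on them. By \eqref{metric} their images have speed $\cosh\om$ and geodesic curvature $|\om_y|/\cosh\om\leq C_1\om$ in absolute value. Letting $R\to\infty$, a subsequence of these curves converges to a complete geodesic through $q$ contained in $\overline\Om$.

As $\Om$ is convex, it lies on one side of a geodesic $\gamma$ through $q$. Any complete geodesic through $q$ in $\overline\Om$ must then be $\gamma$. Therefore $\gamma\subset\partial\Om$, it is unique, and the limit does not depend on the subsequence.
\end{proof}

We call these geodesics the {\em sides} of $\Om$. By convexity, near a point of a side $\Om$ coincides with a half-disk. Since horizontal and vertical directions are orthogonal for $F^*g$, the image of the vertical direction becomes normal to a side as we approach it.

\begin{definition}[{\bf{\em Short rays}}]
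A vertical ray $\ell$ is {\em short} if
\[
\int_0^\infty\om(\ell(y))\,dy<\infty .
\]
\end{definition}

\begin{proposition}[{\bf{\em Short rays and sides}}]\label{short}
If $\ell$ is a short ray, then $\om(\ell(y))\to0$ and $F(\ell(y))$ converges to a point of $\partial\Om$. Each side of $\Om$ contains the limit point of some short ray.
\end{proposition}

\begin{proof}
If $\om(\ell(y))\geq\e$ with $\e\leq1$, then $\om\geq\e/2$ on an interval of fixed length, by Lemma \ref{apriori}-(2). Hence $\om\to0$ along a short ray. By \eqref{metric} the curve $F\circ\ell$ has finite length $\int\sinh\om\,dy$, so it has a limit. If this limit were in $\Om$, then $\ell$ would converge to a point of $X$, where $\om>0$. Thus the limit is in $\partial\Om$.

Now let $q$ be a point of a side $\gamma$ and let $s$ be the distance to $\gamma$. Choose a disk $B$ of radius $\delta$ about $q$ such that $B\cap\partial\Om\subset\gamma$ and such that, on $F^{-1}(B)$, we have $\om\leq1$ and the image of the vertical direction makes an angle at most $\pi/3$ with the normal direction $\pm\nabla_g s$. Take $p$ with $\dist(F(p),q)<\delta/4$, and follow the vertical geodesic $\ell$ from $p$ in the direction in which $s\circ F$ decreases. While $F\circ\ell$ stays in $B$,
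\[
-(s\circ F\circ\ell)'\geq\tfrac12\sinh\om=\tfrac12\,|(F\circ\ell)'| .
\]
Since $s>0$ on $\Om$, the length of $F\circ\ell$ is at most $2s(F(p))<\delta/2$. So $F\circ\ell$ stays in a compact subset of $B$. By Lemma \ref{apriori}-(3), $\ell$ is defined for all $y\geq0$. It is short, and its limit point lies in $B\cap\partial\Om\subset\gamma$.
\end{proof}

\section{Horns and barriers}

Shortness is a property of the unknown function $\om$. In this section we translate it into a property of $\vp$ alone.

\begin{definition}[{\bf{\em Horns}}]\label{horn}
Let $a:[0,\infty)\to(0,\infty)$ be a $1$-Lipschitz function such that
\begin{equation}\label{wiener}
\int_0^\infty e^{-a(y)}\,dy<\infty,
\end{equation}
and let $T_a=\{x+iy\mid y>0,\ |x|<a(y)\}$. Observe that $a(y)\to\infty$.
\begin{enumerate}
\item A {\em horn} of $\vp$ is a flat chart $\iota:T_a\to X$, for some such $a$. Its {\em axis} is the curve $y\mapsto\iota(iy)$.
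\item Two horns $\iota_1,\iota_2$ are {\em equivalent} if there is $c\in\C$ such that $\iota_2(iy)=\iota_1(c+iy)$ for all large $y$.
\item If $\vp=dh^2$, then $h\circ\iota=c+\zeta$ or $h\circ\iota=c-\zeta$ for a constant $c$. We say that $\iota$ is an {\em upward} horn of $h$ in the first case and a {\em downward} horn in the second.
\end{enumerate}
\end{definition}

Our barriers are built from the modified Bessel functions $K_0$ and $K_2$. These are positive, decreasing, and asymptotic to $\sqrt{\pi/2r}\,e^{-r}$ as $r\to\infty$. In polar coordinates, $K_0(r)$ and $K_2(r)\cos2\theta$ solve $\Delta v=v$. Since $K_0/2\pi$ is the fundamental solution of $1-\Delta$,
\begin{equation}\label{bessel}
\int_{-\infty}^\infty K_0\bigl(\sqrt{a^2+y^2}\bigr)\,dy=\pi e^{-a}\qquad(a>0).
\end{equation}
We compare them with $\om$ and with the angle function $\nu:=\tanh\om$. By \eqref{sinh},
\begin{equation}\label{subsuper}
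\Delta\om\geq\om,\qquad
\Delta\nu=\nu-\frac{2\nu\,|\nabla\om|^2}{\cosh^2\om}\leq\nu .
\end{equation}

\begin{proposition}[{\bf{\em Upper barrier}}]\label{upper}
The axis of a horn, restricted to $y\geq1$, is a short ray.
\end{proposition}

\begin{proof}
After discarding an initial part of the horn we may assume that $a\geq4$. Let $V=\{y>2,\ |x|<a(y)-2\}$. Each point of $\overline V$ is the center of a unit disk in $T_a$, so that $\om\leq4$ on $\overline V$ by Lemma \ref{apriori}-(1).

The points $p_k^\pm=\pm a(k)+ik$, $k=0,1,\dots$, lie outside $\overline V$. Each point of the two lateral parts of $\partial V$ is at distance less than $4$ from one of them. Hence
\[
v(\zeta)=e^{2-y}+\frac1{K_0(4)}\sum_{k\geq0}\bigl(K_0(|\zeta-p_k^+|)+K_0(|\zeta-p_k^-|)\bigr)
\]
satisfies $\Delta v=v$ in $V$ and $v\geq1$ on $\partial V$.

For $\e>0$ the function $w=\om-4v-\e(\cosh x+\cosh y)$ satisfies $\Delta w\geq w$, and it is negative on $\partial V$ and near infinity. Thus $w\leq0$, and letting $\e\to0$ we get $\om\leq4v$ in $V$. By \eqref{bessel},
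\[
\int_2^\infty\om(iy)\,dy\leq4+\frac{8\pi}{K_0(4)}\sum_{k\geq0}e^{-a(k)}.
\]
The sum is finite by \eqref{wiener}, because $a$ is $1$-Lipschitz.
\end{proof}

\begin{proposition}[{\bf{\em Lower barrier}}]\label{lower}
Every short ray is, after discarding an initial part, the axis of a horn.
\end{proposition}

\begin{proof}
Let $\ell$ be short. We may assume that $\om<1$ on $\ell$. Extend the map $\iota(iy)=\ell(y)$ to a flat chart by following the horizontal geodesics through the points of $\ell$. Let $b(y)\in(0,\infty]$ be the supremum of the numbers $r$ such that $\iota(x+iy)$ is defined, with $\om<1$, for $|x|<r$.

The function $b$ is lower semicontinuous. Since $\om(\ell(y))\to0$, Lemma \ref{apriori}-(3) shows that $b(y)\to\infty$. It also shows that, when $b(y)<\infty$, the chart is defined near both points $\pm b(y)+iy$. By the definition of $b$, we have $\om=1$ at one of them. We set
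\[
\hat b(y)=\min\{b(y),\,1+y/2\},\qquad
a(y)=\min_{y'\geq0}\bigl(\hat b(y')+|y-y'|\bigr).
\]
Then $a$ is positive and $1$-Lipschitz, $a\leq b$, and $a(y)\to\infty$. So $\iota$ is a flat chart on $T_a$, with $\om\leq1$ on $\overline{T_a}$. It remains to prove \eqref{wiener}.

Let $Z=\{y\mid a(y)=\hat b(y)\}$. For each integer $k\geq0$ such that $Z$ meets $[k,k+1)$, choose $y_k\in Z\cap[k,k+1)$ and set $a_k=a(y_k)$. Given $y$, a point $y'$ realizing the minimum that defines $a(y)$ belongs to $Z$. If $y'\in[k,k+1)$, we get $a(y)\geq a_k+|y-y_k|-2$. Therefore
\[
\int_0^\infty e^{-a}\,dy\leq2e^2\sum_ke^{-a_k}.
\]
The indices with $a_k=1+y_k/2$ give a finite sum. For the others, $a_k=b(y_k)<1+y_k/2$. Let $I$ be the set of these other indices for which $y_k\geq2$ and $a_k\geq A$, where $A\geq3$ is an absolute constant fixed in Claim 1 below. This omits only finitely many of them. We must show that $\sum_{k\in I}e^{-a_k}<\infty$.

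For $k\in I$, let $p_k$ be one of the points $\pm a_k+iy_k$ at which $\om=1$. It is a vertex of the square
\[
Q_k=\{|x|+|y-y_k|<a_k\},
\]
whose sides have length $\sqrt2\,a_k$. Since $a$ is $1$-Lipschitz and $a_k<y_k$, we have $Q_k\subset T_a$. Take polar coordinates $(r,\theta)$ at $p_k$, with $\theta$ measured from the direction of the center $iy_k$. We define
\[
v_k=\bigl(K_2(r)\cos2\theta-K_2(\sqrt2\,a_k)\bigr)^+\quad\text{if }|\theta|<\pi/4,
\]
and $v_k=0$ otherwise. Away from $p_k$, this function is continuous and satisfies $\Delta v_k\geq v_k$ in the sense of distributions. It is positive only where $r<\sqrt2\,a_k$ and $|\theta|<\pi/4$, hence only inside $Q_k$.

\smallskip
\noindent{\bf Claim 1.} If $A$ is large, then $\int_0^\infty v_k(iy)\,dy\geq c\,e^{-a_k}$ for $k\in I$, with an absolute constant $c>0$.

\smallskip
\noindent{\bf Claim 2.} There is an absolute constant $M$ such that, for every finite set $J\subset I$, we have $\sum_{k\in J}v_k(iy)\leq M\,\nu(iy)$ for all $y\geq0$.
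\smallskip

Granting the claims, we obtain
\[
c\sum_{k\in I}e^{-a_k}\leq M\int_0^\infty\nu(iy)\,dy\leq M\int_0^\infty\om(\ell(y))\,dy<\infty,
\]
which is what we need.

For Claim 1, consider the points $iy$ with $|y-y_k|\leq\sqrt{a_k}$. There $r\leq a_k+\frac12$ and $\cos2\theta\geq\frac12$. Hence, for $a_k$ large,
\[
v_k(iy)\geq\tfrac12K_2(a_k+\tfrac12)-K_2(\sqrt2\,a_k)\geq c\,a_k^{-1/2}e^{-a_k}.
\]
Integrating over this interval gives the claim.

We turn to Claim 2. Let $D_k$ be the open unit disk about $p_k$, let $E=\overline{T_a}\setminus\bigcup_{k\in J}D_k$, and let $v=\sum_{k\in J}v_k$. As each interval $[k,k+1)$ contains at most one of the $y_k$, on $E$ we have
\[
v\leq\sum_{k}K_2\bigl(\max\{1,|y-y_k|\}\bigr)\leq C_2,
\]
where $C_2$ is absolute.

Any point of $\overline{T_a}\cap\partial D_k$ can be joined to $p_k$ inside $\overline{T_a}$ by a path of length at most $4$: move horizontally to $|x|=a_k-1$, then vertically to $y=y_k$, then horizontally to $p_k$. Since $\om\leq1$ along this path and $\om(p_k)=1$, Lemma \ref{apriori}-(2) gives $\om\geq e^{-4C_1}$ at that point.

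Set $M=C_2/\tanh(e^{-4C_1})$ and $w=v-M\nu$. Then $w\leq0$ on $E\cap\partial D_k$. Also $w<0$ wherever $v=0$, in particular on $E\cap\partial T_a$ and outside a compact set. By \eqref{subsuper}, $\Delta w\geq w$ in the interior of $E$, so $w$ has no positive maximum there. Thus $w\leq0$ on $E$. As $E$ contains the axis, Claim 2 follows.
\end{proof}

\section{Classification of entire minimal graphs}

\begin{theorem}[{\bf{\em Harmonic diffeomorphisms onto $\hd$}}]\label{main}
Let $\vp$ be an admissible holomorphic quadratic differential on $\D$ or $\C$.
\begin{enumerate}
\item $\vp$ is the Hopf differential of a harmonic diffeomorphism onto $\hd$ preserving orientation if and only if $\vp$ has no horn. This diffeomorphism is $F_\vp$, and it is unique up to positive isometries.
\item For each horn $\iota$, the point $F_\vp(\iota(iy))$ converges as $y\to\infty$ to a point on a side of the image of $F_\vp$. This defines a bijection between the equivalence classes of horns and the sides.
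\end{enumerate}
\end{theorem}

\begin{proof}
By Propositions \ref{upper} and \ref{short}, each horn determines a side. By Propositions \ref{short} and \ref{lower}, each side is determined by some horn. Since $\Om=\hd$ exactly when there is no side, (1) follows from Theorem \ref{wan} and the remark after it.

Equivalent horns determine the same side, by the last assertion of Lemma \ref{side}. Conversely, suppose that the axes of two horns $\iota_1,\iota_2$ lead to points $q_1,q_2$ of the same side $\gamma$. Let $s$ be the distance to $\gamma$. Near $\gamma$ the image of the vertical direction is almost normal. Hence $s\circ F$ is eventually strictly monotone along each axis, and it decreases since it tends to $0$. Fix a final part $\ell_2$ of the second axis on which $s\circ F$ has negative derivative and whose image stays within distance $\frac12$ of $q_2$.

Let $R=\dist(q_1,q_2)+2$. By Lemma \ref{side}, for large $y$ the curve $\Gamma_y=F(\iota_1([-R,R]+iy))$ is, in Fermi coordinates along $\gamma$, the graph of a small positive function over an interval containing the $1$-neighborhood of $q_2$. The curve $F\circ\ell_2$ starts above this graph and ends on $\gamma$, so it meets $\Gamma_y$. As $F$ is injective, $\iota_2(iy')=\iota_1(x+iy)$ for some $y'$ and some $|x|\leq R$.

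The vertical direction is almost normal to $\gamma$ all along $\Gamma_y$. So $s\circ F$ decreases in the upward direction of $\iota_1$ at $x+iy$, as it does at $iy$. The upward directions of $\iota_1$ and $\iota_2$ therefore agree at the common point. If $y$ is large, the whole half-line above $x+iy$ lies in the domain of $\iota_1$. Thus $\iota_2(iy'+it)=\iota_1(x+iy+it)$ for all $t\geq0$, and the horns are equivalent.
\end{proof}

\begin{theorem}[{\bf{\em Bernstein problem in $\hd\times\R$}}]\label{bernstein}
\leavevmode
\begin{enumerate}
\item The entire minimal graphs in $\hd\times\R$ are exactly the surfaces $\Sigma_h$, where $h$ is a holomorphic function on $\D$, or a nonconstant entire function, without horns. The correspondence is one-to-one up to the normalizations of Proposition \ref{complete}.
\item Any other complete vertical minimal graph $\Sigma_h$ lies over a convex domain bounded by complete geodesics. Its height function tends to $+\infty$ or to $-\infty$ on each side. The sides with value $+\infty$ (resp. $-\infty$) are in bijection with the classes of upward (resp. downward) horns of $h$.
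\end{enumerate}
\end{theorem}

\begin{proof}
An entire graph is complete, and a nonconstant affine function on $\C$ has horns. So (1) follows from Proposition \ref{complete} and Theorem \ref{main}.

For (2), let $u$ be the height function, defined on $\Om$, and let $\gamma$ be a side. The gradient of $u$ points along the image of the vertical direction. By Lemma \ref{side}, the derivative of $u$ normal to $\gamma$ has a constant sign in a one-sided neighborhood of $\gamma$. Thus $u$ is monotone on short normal segments ending at $\gamma$. It is unbounded on each of them, since the graph over such a segment has infinite length by completeness. By Dini's theorem, $u\to+\infty$ or $u\to-\infty$ locally uniformly along $\gamma$. The sign is that of $\im h$ along the axis of a corresponding horn.
\end{proof}

\begin{remark}[{\bf{\em Examples}}]
Let $h$ map $\D$ conformally onto a plane domain $U$. Then $\Sigma_h$ is entire if and only if $U$ contains no translate of a region $\pm T_a$.
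\begin{enumerate}
\item For the upper half-plane there is one class of horns. Here $\tanh(\om/2)=e^{-y}$, and $\Sigma_h$ is the surface $M_1$ of \cite{ST1,ST2}.
\item Let $U=\{y>0,\ |x|<\log(y+2)\}$ and $t>0$. Then $\Sigma_{th}$ is entire exactly when $t\leq1$, while $\Sigma_{te^{i\theta}h}$ is entire for all $t$ if $\theta\notin\pi\mathbb Z$. So being entire is preserved neither by scaling the Hopf differential nor by passing to the associate surfaces of \cite{HST}.
\end{enumerate}
\end{remark}

The definition of a horn makes sense on any Riemann surface. This extends to open surfaces the parametrization of hyperbolic metrics by Hopf differentials, known for closed surfaces \cite{Wo}.

\begin{corollary}[{\bf{\em Arbitrary Riemann surfaces}}]
Let $S$ be a Riemann surface other than the sphere. Consider the complete metrics $g_S$ of curvature $-1$ on $S$ for which the identity $S\to(S,g_S)$ is harmonic. The Hopf differential maps this set bijectively onto the set of holomorphic quadratic differentials on $S$ without horns, the zero differential being excluded when $S$ is covered by $\C$.
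\end{corollary}

\begin{proof}
Horns lift to the universal cover $X$ and project from it, and nonzero constant differentials on $\C$ have horns. The developing map of $g_S$ is a harmonic diffeomorphism from $X$ onto $\hd$. Conversely, if $\vp$ is lifted from $S$, then by uniqueness $F_\vp^*g$ is invariant under the deck group. We conclude by Theorem \ref{main}.
\end{proof}

\section{Entire graphs conformal to the plane}\label{S.plane}

A nonconstant polynomial has an inverse branch on a half-plane $\{y>y_0\}$, so it has horns. We show that there is no other obstruction coming from growth.

Let $m:[0,\infty)\to[1,\infty)$ be continuous, with $m(r)/r^N\to\infty$ for every $N$. We denote by $\mathcal E_m$ the Banach space of entire functions obtained by completing the polynomials in the norm $\sup|h(z)|/m(|z|)$.

\begin{theorem}[{\bf{\em Parabolic entire graphs are generic}}]\label{generic}
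Let $\mathcal E$ be either the space of all entire functions, with locally uniform convergence, or one of the spaces $\mathcal E_m$. For $h$ in a dense $G_\delta$ subset of $\mathcal E$, the surface $\Sigma_h$ is an entire minimal graph, and its projection is a harmonic diffeomorphism from $\C$ onto $\hd$.
\end{theorem}

\begin{proof}
For $p\in\mathbb Q+i\mathbb Q$, let $\mathcal U_p^\pm$ be the set of nonconstant $h\in\mathcal E$ for which there is a path from $p$ to a critical point of $h$ along which
\[
|\re(h-h(p))|<1,\qquad \pm\im(h-h(p))>-1 .
\]
These sets are open, by Hurwitz's theorem.

We show that $\mathcal U_p^+$ is dense; the other sign is symmetric. Let $h$ be a nonconstant polynomial and $x_0=\re h(p)$. Lift the upward vertical half-line from $h(p)$ through $h$, starting at $p$. If the lift meets a critical point, then $h\in\mathcal U_p^+$. Otherwise it exists for all time, as $h$ is proper. In this case set
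\[
h_T=h+\frac{i}{2T}\,(h-x_0)^2 .
\]
At the point of the lift where $h=x_0+iy$, we have $h_T=x_0+i(y-y^2/2T)$ and $h_T'=(1-y/T)h'$. Thus, for large $T$, the lift reaches a critical point of $h_T$ at $y=T$, and until then $h_T$ moves vertically upward. So $h_T\in\mathcal U_p^+$, and $h_T\to h$ in $\mathcal E$ as $T\to\infty$.

By Baire's theorem, the intersection of all the $\mathcal U_p^\pm$ is a dense $G_\delta$. Suppose that a function $h$ in it has an upward horn, with $h\circ\iota=c+\zeta$. Choose $y_0$ such that $T_a\supset\{|x|<2,\ y>y_0-1\}$, and a rational point $p$ in the open set $\iota(\{|x|<1,\ y>y_0\})$. Let $\beta$ be the path given by $h\in\mathcal U_p^+$. Then $h\circ\beta-c$ stays in $T_a$. The paths $\beta$ and $\iota(h\circ\beta-c)$ are lifts of $h\circ\beta$ starting at $p$, and the second contains no critical point. Hence they coincide, which is absurd since $\beta$ ends at a critical point. Downward horns are excluded in the same way, and Theorem \ref{bernstein} applies.
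\end{proof}

\begin{corollary}[{\bf{\em An explicit example}}]
Let $n_1=4$, $n_{k+1}=4^{n_k}$ and
\[
h(z)=\int_0^z\prod_{k\geq1}\Bigl(1-\bigl(2^{-k}w\bigr)^{n_k}\Bigr)\,dw .
\]
Then $\Sigma_{\lambda h}$ is an entire minimal graph conformal to $\C$ for every $\lambda\in\C\setminus\{0\}$.
\end{corollary}

\begin{proof}
On the circle $|z|=2^k$ we have $|h'|\leq2^{k+1+s_k}$, where
\[
s_k=\sum_{j<k}(k-j)n_j=(1+o(1))\,n_{k-1}.
\]
Each point of this circle is joined to a zero of $h'$ by an arc of Euclidean length at most $\pi2^k/n_k$. For the differential $\lambda^2dh^2$, this arc has flat length at most $|\lambda|\,2^{2k+3+s_k-2n_{k-1}}$, which tends to $0$. So, for large $k$, no point of the circle is the center of a flat chart of radius $1$.

The axis of a horn leaves every compact set, since $\om\to0$ along it. Hence it crosses all these circles for large $k$. But all its points with $y$ large are centers of flat charts of radius $1$. Thus there is no horn.
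\end{proof}

\section{Entire graphs conformal to the disk}\label{S.disk}

For $\vp=f\,dz^2$ on $\D$ we set
\[
\Lambda(\vp)=\limsup_{|z|\to1}\frac{(1-|z|^2)\,|f(z)|^{1/2}}{\log\log\frac1{1-|z|}} .
\]
Wan's condition for quasiconformality \cite{W} is that the numerator be bounded.

\begin{theorem}[{\bf{\em Sharp growth condition}}]\label{growth}
If $\Lambda(\vp)<4/\pi$, then $F_\vp$ maps $\D$ onto $\hd$. In particular, $\Sigma_h$ is entire if $\Lambda(dh^2)<4/\pi$. There is a function $h$ with $\Lambda(dh^2)=4/\pi$ for which $\Sigma_h$ is not entire.
\end{theorem}

\begin{proof}
We write $\lambda_U$ for the density of the hyperbolic metric of a plane domain $U$. For the strip $|x|<b$, its minimum is $\pi/2b$ and is attained on the middle line.

Suppose that $\iota:T_a\to\D$ is a horn, and fix $\e\in(0,\frac12)$. Let $Y$ be large and $b=(1-\e)\log Y$. A unit interval on which $a$ takes a value less than $b$ contributes at least $e^{-1}Y^{\e-1}$ to the integral \eqref{wiener}. Hence there are only $O(Y^{1-\e})$ such intervals with integer endpoints. It follows that $T_a$ contains a rectangle $Q$ of half-width $b$ and height $Y^{\e/2}$, centered at a point $iy$ with $Y\leq y\leq2Y$. Its density at the center is $(1+o(1))\pi/2b$ as $Y\to\infty$.

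Let $z=\iota(iy)$. As $|f(z)|^{1/2}|\iota'(iy)|=1$, the Schwarz--Pick lemma gives
\[
(1-|z|^2)\,|f(z)|^{1/2}\geq\frac2{\lambda_Q(iy)}=\Bigl(\frac4\pi-o(1)\Bigr)(1-\e)\log Y .
\]
In particular $|z|\to1$. On the other hand, $\lambda_{T_a}$ is bounded on the part $y\geq1$ of the axis. So the hyperbolic distance from $0$ to $z$ is $O(Y)$, and $\log\log\frac1{1-|z|}\leq\log Y+O(1)$. Letting $Y\to\infty$ and then $\e\to0$, we get $\Lambda(\vp)\geq4/\pi$. By Theorem \ref{main}, this proves the first assertion.

For the example, take $a(y)=\log(y+3)+2\log\log(y+3)$, which is positive, $1$-Lipschitz and satisfies \eqref{wiener}. Let $h$ map $\D$ conformally onto $T=T_a$. Then $h^{-1}$ is a horn, so $\Sigma_h$ is not entire and $\Lambda(dh^2)\geq4/\pi$. We have $(1-|z|^2)|h'(z)|=2/\lambda_T(h(z))$.

As $y\to\infty$, the domains $(T-iy)/a(y)$ converge to the strip $|x|<1$ in the sense of Carath\'eodory. Therefore
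\[
\lambda_T(x+iy)\geq(1-o(1))\,\frac{\pi}{2a(y)}
\]
uniformly for $|x|\leq\frac34a(y)$. For the other values of $x$, the same bound follows from Koebe's estimate $\lambda_T\geq1/(2\dist(\cdot,\partial T))$.

Koebe's estimate also gives $\lambda_T\geq1/2a(y)$ everywhere. So the hyperbolic distance from $h(0)$ to a point of large height $y$ is at least $c\,y/\log y$. Hence, if $y=\im h(z)\to\infty$, we have
\[
(1-|z|^2)|h'(z)|\leq\Bigl(\frac4\pi+o(1)\Bigr)\log y,\qquad
\log\log\frac1{1-|z|}\geq(1-o(1))\log y .
\]
Where $y$ stays bounded, so does $(1-|z|^2)|h'(z)|$. Thus $\Lambda(dh^2)\leq4/\pi$, and the theorem is proved.
\end{proof}

\end{document}
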